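\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{nonexample}[theorem]{Non-Example}
\newtheorem{remark}[theorem]{Remark}

\def\oD{{\mathcal D}} \def\oO{{\mathcal O}} \def\oP{{\mathcal P}}
\def\oQ{{\mathcal Q}} \def\oM{{\mathcal M}} \def\oT{{\mathcal T}}
\def\bC{{\mathbf C}} \def\Inj{{\mathbf{Inj}}}
\def\Op{{\mathtt{Op}}} \def\Cyc{{\mathtt{Cyc}}}
\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\FF{{\mathbb F}}
\def\DD{{\mathbb D}}
\newcommand{\legs}[1]{(\!(#1)\!)}
\newcommand{\glue}{\mathbin{{}_a\circ_b}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Map}{Map}
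\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Sph}{Sph}
\DeclareMathOperator{\Ball}{Ball}

\title{Cloven little discs:\\
The dimensions in which the little discs operad is cyclic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the operad of unframed little $n$-discs is weakly equivalent
to a cyclic operad if and only if $n=1$ or $n=3$. For $n\geq3$, its
completion at a prime $p$ is equivalent to a cyclic operad if and only if
$n=2d-1$, where $d=2$ or $d$ divides $p-1$. The obstruction appears when
arities are taken in unordered finite sets: functorial lifts of bijections
that move the output produce a delooping of the sphere $S^n$.
\end{abstract}

\tableofcontents

\section*{Introduction}

An element of the $k$th component $\oO(k)$ of an operad has $k$ inputs and
one output, and the symmetric group $\Sigma_k$ permutes the inputs. In a
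\emph{cyclic} operad of Getzler and Kapranov~\cite{GK}, the output may be
permuted too. This is the structure needed to speak about invariant inner
products on $\oO$-algebras. It can be presented in two ways:
\begin{itemize}
\item[(i)] \emph{skeletally}, as an extension of the $\Sigma_k$-action on
$\oO(k)$ to the permutations of $\{0,1,\ldots,k\}$, compatible with the
composition, or
\item[(ii)] \emph{non-skeletally}, as a collection $\oP\legs S$ indexed by
nonempty finite sets of \emph{legs}, none of which is preferred, with gluing
operations
\begin{equation}\label{gluing}
\glue\ :\oP\legs{S\sqcup\{a\}}\times\oP\legs{T\sqcup\{b\}}
\longrightarrow\oP\legs{S\sqcup T}.
\end{equation}
\end{itemize}

Let $\oD_n$, $n\geq1$, be the operad of little $n$-discs. This article
answers the following question.
\begin{quote}
\emph{For which $n$ is $\oD_n$ weakly equivalent to the underlying operad of
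a cyclic operad?}
\end{quote}
The operad $\oD_1$ is equivalent to the associative operad, which is cyclic.
For even $n$, the homology of $\oD_n$ is a regraded Gerstenhaber operad,
which is not cyclic~\cite[\S3]{GK}. For odd $n\geq3$ the homology is a
regraded Poisson operad. That operad is cyclic, so homology gives no
obstruction. Budney~\cite{Budney} proved, confirming a conjecture of
Salvatore, that the \emph{framed} little discs operads are equivalent to
cyclic operads in all dimensions. His model uses the rotations of the discs
in an essential way. To our knowledge, the unframed question has remained
open for every odd $n\geq3$.

Our terminology and non-skeletal viewpoint follow Markl's paper~\cite{Markl}. There, a structure indexed
by finite ordinals is extended to all finite sets by means of a
\emph{cleavage}, a functorial choice of lifts of bijections. The extension is
a colimit over all labellings, so it can be computed in whichever labelling
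is convenient. We regard a cyclic structure on $\oD_n$ as a cleavage and
extend. The elements of the extension behave like configurations of points in
an unknown space. Once a leg is chosen as the output, it looks like a point at
infinity and the remaining legs look like points of $\RR^n$. By using
different outputs for different parts of the calculation, we reconstruct the
unknown space and find that it is $S^n$. These spheres form a fibration whose
total space is contractible, so $S^n$ is a loop space.

\medskip\noindent
{\bf Terminology and notation.}
Operads are one-coloured and symmetric, have an identity, and have components
in all arities $k\geq0$. The convention without arity $0$ is treated in the
Appendix. Spaces are simplicial sets, and compactly generated topological
spaces are tacitly replaced by their singular complexes. A weak equivalence
of operads is a morphism which is a weak homotopy equivalence in each arity.
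We put $[k]:=\{0,\ldots,k\}$, and write $\Inj_m$ for the category of finite
sets with at least $m$ elements and their injections. Finally, $\Conf(T)$ is
the space of injections of a finite set $T$ into $\RR^n$.

\medskip\noindent
{\bf Results and novelties.}
Theorem~\ref{main} says that the answer is $n=1$ and $n=3$. Thus $\oD_3$ has
a cyclic model, which we describe explicitly, while $\oD_5,\oD_7,\ldots$ have
none. Theorem~\ref{padic} gives the answer after completion at any prime, for
all $n\geq3$. By Theorem~\ref{noconstants}, both results remain true for
operads without nullary operations.

Several ingredients are borrowed. The non-skeletal form of cyclic operads is
classical~\cite{GK,MSS}, and from~\cite{Markl} we take a viewpoint rather than a
theorem. Our model of $\oD_3$ is a reduction of the structure group in
Budney's operad of conformal balls. In each separate arity, the additional
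symmetry of the configuration spaces of $\RR^3$ that comes from the group
$S^3$ was known~\cite{ER,MPY}. What we add is its compatibility with operadic
composition. The groups used at odd primes are Sullivan's
spheres~\cite{Sullivan}.

\medskip\noindent
{\bf Plan of the paper.}
Section~\ref{s:cloven} describes cyclic operads through cleavages.
Section~\ref{s:conf} derives the obstruction, and Section~\ref{s:balls}
constructs the cyclic model of $\oD_3$. The two classification theorems are
stated and proved in Section~\ref{s:main}. The Appendix removes the nullary
operations.

\medskip\noindent
{\bf Requirements.}
We use the basic language of $\infty$-categories~\cite{HTT} and standard
properties of $p$-completion~\cite{Bousfield,BK}. The known solution of
Steenrod's problem for polynomial rings in one variable is quoted in
Section~\ref{s:main}. The Appendix also quotes a theorem of Horel, Krannich
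and Kupers.

\section{Cloven operads}\label{s:cloven}

For an operad $\oO$ and a finite set $T$, let $\oO(T)$ be the space of
operations with inputs labelled by~$T$.

\begin{definition}
A \emph{cleavage} of $\oO$ assigns to each permutation $\sigma$ of $[k]$,
$k\geq0$, a \emph{lift} $\widetilde\sigma:\oO(k)\to\oO(k)$. We require that
$\widetilde{\sigma\tau}=\widetilde\sigma\widetilde\tau$, and that
$\widetilde\sigma$ is the given relabelling of the inputs whenever
$\sigma(0)=0$.
\end{definition}

The \emph{extension} of an operad with a cleavage is formed as
in~\cite{Markl}. If $S$ has $k+1$ elements, then $\oO\legs S$ is the space of
pairs $(\omega,x)$, where $\omega:S\to[k]$ is a bijection and $x\in\oO(k)$,
modulo $(\omega,x)\sim(\sigma\omega,\widetilde\sigma x)$. Since the lifts are
functorial, each $\omega$ identifies $\oO\legs S$ with $\oO(k)$. For
$r\in S$, the bijections with $\omega(r)=0$ therefore give a canonical
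isomorphism
\begin{equation}\label{root}
\oO\legs S\cong\oO(S\setminus\{r\}).
\end{equation}
When we use~\eqref{root}, we say that we take $r$ as the \emph{root}.

Let $x\in\oO\legs{S\sqcup\{a\}}$ and $y\in\oO\legs{T\sqcup\{b\}}$. Each
$r\in S\sqcup T$ determines a composite in $\oO\legs{S\sqcup T}$. If
$r\in S$, we root $x$ at $r$ and $y$ at $b$, and form $x\circ_ay$. If
$r\in T$, we root $y$ at $r$ and $x$ at $a$, and form $y\circ_bx$.

\begin{definition}\label{cyclic}
A \emph{cyclic operad} is an operad with a cleavage such that this composite
is independent of $r$, and the identity in $\oO(1)$ is fixed by the
transposition of $[1]$.
\end{definition}

Written out for the cycles $(0\,1\,\cdots\,k)$, this is the definition
of~\cite{GK}, cf.~\cite[Section~II.5.1]{MSS}. We denote the underlying operad
of a cyclic operad $\oP$ by $U\oP$. The next lemma is well known.

\begin{lemma}\label{thick}
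Cyclic operads are equivalent to functors $S\mapsto\oP\legs S$ on nonempty
finite sets and bijections, equipped with operations~\eqref{gluing} for
$S\sqcup T\neq\emptyset$ that are natural, commutative and associative, and
have a two-legged unit fixed by the transposition of its legs.
\end{lemma}

\begin{proof}
Let $x\glue y$ be the composite of Definition~\ref{cyclic}. Each of the
listed axioms equates two elements of some $\oP\legs S$. After a root in $S$
is chosen, it follows from the axioms of an operad. Conversely, the
restriction $\oP(k):=\oP\legs{[k]}$ is an operad, in which $\circ_i$ glues
the leg $i$ to the leg $0$. Functoriality in bijections gives the cleavage.
The two constructions are mutually inverse by~\eqref{root}.
\end{proof}

\begin{example}\label{torsors}
Let $G$ be a topological or simplicial group and $\varepsilon\in G$ an
element with $\varepsilon^2=1$. We call the pair a \emph{group with
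involution}. Put
\[
\oT(G)\legs S:=G\backslash G^S,
\]
the quotient by simultaneous left translation. To glue $[g]$ and $[h]$ along
$a$ and $b$, choose representatives with $g_a=h_b\varepsilon$ and take the
class of the family formed by the remaining $g_s$ and $h_t$. The matching
condition is symmetric because $\varepsilon^2=1$. It determines the two
representatives up to a common translation. Associativity follows by matching
three representatives at once, and the unit is
$[\varepsilon,1]=[1,\varepsilon]$. Hence $\oT(G)$ is a cyclic operad.

The normalization $g_0=\varepsilon$ identifies $U\oT(G)$ with the operad
$G^\bullet$ whose components are $G^k$, with
\[
(g_1,\ldots,g_k)\circ_i(h_1,\ldots,h_l)=
(g_1,\ldots,g_{i-1},g_ih_1,\ldots,g_ih_l,g_{i+1},\ldots,g_k).
\]
This operad does not depend on $\varepsilon$.
\end{example}

\noindent
{\bf Homotopy theory.}
Let $\Op$ and $\Cyc$ be the $\infty$-categories obtained from operads and
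cyclic operads by inverting the weak equivalences. Both structures are
algebras over multi-sorted algebraic theories. By~\cite{Bergner}
and~\cite[Corollary~5.5.9.3]{HTT}, $\Op$ and $\Cyc$ are the
$\infty$-categories of space-valued functors on these theories that preserve
finite products. In particular, they are presentable and their limits are
computed arity-wise. We call an operad \emph{homotopy cyclic} if it is
equivalent in $\Op$ to $U\oP$ for some $\oP\in\Cyc$.

Let $L_p$ be the localization of spaces with respect to
$H_*(-;\FF_p)$~\cite{Bousfield}. On nilpotent spaces it agrees with
$p$-completion, and it preserves fibre sequences of connected nilpotent
spaces with simply connected base~\cite[II.4.8]{BK}. We shall treat two cases
together:
\begin{equation}\label{cases}
L=\mathrm{id},\ \Bbbk=\ZZ,\ n\geq1,\qquad\text{or}\qquad
L=L_p,\ \Bbbk=\FF_p,\ n\geq3.
\end{equation}
An \emph{$L$-equivalence} is a map inverted by $L$, and a space $Y$ is
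\emph{$L$-contractible} if $LY\simeq*$. The $L$-equivalences are closed under
homotopy colimits and finite products, and $L$ preserves finite products.
Applied arity-wise, $L$ therefore gives localizations of $\Op$ and $\Cyc$
that commute with $U$.

\section{The category of configurations}\label{s:conf}

In this section $L$, $\Bbbk$ and $n$ are as in~\eqref{cases}, and $\oP$ is a
cyclic operad with $U\oP\simeq L\oD_n$. All colimits and fibres are taken in
the $\infty$-category of spaces.

\begin{lemma}\label{forget}
The assignment $S\mapsto\oP\legs S$ extends to a functor $X$ on
$\Inj_1^{\rm op}$ with the following property. The functor
$Z(T):=X(T\sqcup\{0\})$ on $\Inj_0^{\rm op}$ is equivalent to
$T\mapsto L\Conf(T)$.
\end{lemma}

\begin{proof}
We may assume that the components of $\oP$ are Kan complexes. There are then
a cofibrant operad $\oQ$, a weak equivalence $\oQ\to\oD_n$, and a morphism
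$\oQ\to U\oP$ which is an $L$-localization in each arity. Choose a vertex of
$\oQ(0)$ and let $u$ be its image in $\oP\legs{\{0\}}$.

For $\emptyset\neq T\subset S$, define $\oP\legs S\to\oP\legs T$ by gluing
$u$ to each leg in $S\setminus T$. By Lemma~\ref{thick}, the order of the
gluings is irrelevant and the result is natural in bijections. This
defines~$X$. Inserting the chosen nullary operations likewise makes $\oQ(T)$
and $\oD_n(T)$ functors on $\Inj_0^{\rm op}$, and we obtain natural maps
\[
Z(T)\longleftarrow\oQ(T)\longrightarrow\oD_n(T)\longrightarrow\Conf(T).
\]
The first is an $L$-localization. The other two are weak equivalences, the
last one being given by the centres of the discs.
\end{proof}

\begin{lemma}\label{swindle}
The space $\colim_{T\in\Inj_1^{\rm op}}Z(T)$ is $L$-contractible.
\end{lemma}

\begin{proof}
It suffices to show that $\colim_{\Inj_1^{\rm op}}\Conf(T)$ is contractible.
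This is the classifying space of the topological category of pairs $(T,x)$,
with $T$ a nonempty finite ordinal and $x\in\Conf(T)$. Its morphisms are the
injections compatible with the maps to $\RR^n$.

Choose an embedding $j:\RR^n\to\RR^n$ that is isotopic to the identity and
misses a point $v$. The endofunctor $x\mapsto jx$ induces a map homotopic to
the identity of the classifying space. The natural transformations
$jx\to jx\sqcup\{v\}\leftarrow\{v\}$ show that this map is also
null-homotopic.
\end{proof}

Let $|\text{-}|:\bC\to\Inj_1$ be the right fibration classified by $X$. An
object $c$ of $\bC$ is a point of $X(|c|)$. We call it a \emph{configuration}
of \emph{cardinality} $|c|$. Since $\bC\to\Inj_1$ is a right fibration, the
slice $\bC_{/c}$ is equivalent to the poset of nonempty subsets
$T\subset|c|$. We write $c_T$ for the corresponding restriction of~$c$. Let
$\bC_2\subset\bC$ be the full subcategory lying over $\Inj_2$.

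Forgetting an additional leg $*$ is a natural map
$X(T\sqcup\{*\})\to X(T)$. Its fibres form a functor on $\bC^{\rm op}$,
\[
F(c):=\text{the fibre of }X(|c|\sqcup\{*\})\to X(|c|)\text{ over }c.
\]
One should think of $F(c)$ as the complement of the configuration $c$. We
glue the complements of all subconfigurations by setting
\begin{equation}\label{sph}
\Sph(c):=\colim_{d\in\bC^{\rm op}}\ F(d)\times\Map_\bC(d,c)
\ \simeq\colim_{\emptyset\neq T\subset|c|}F(c_T),
\end{equation}
where the subsets are ordered by reverse inclusion. The two expressions agree
because $\bC_{/c}\to\bC$ is the right fibration classified by
$\Map_\bC(-,c)$. The first one shows that $\Sph$ is a covariant functor
on~$\bC$. In the second one, morphisms act by inclusions of the indexing
posets.

\begin{lemma}\label{sphere}
For each $c\in\bC_2$ we have $L\Sph(c)\simeq LS^n$. The functor $\Sph$ sends
all morphisms of $\bC_2$ to $L$-equivalences.
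\end{lemma}

\begin{proof}
Write $|c|=S\sqcup\{s\}$ with $S\neq\emptyset$. Separating the subsets that
contain $s$ from those that do not gives the usual decomposition of the
colimit of a punctured cube: $\Sph(c)$ is the pushout of
\begin{equation}\label{pushout}
\Sph(c_S)\longleftarrow
\colim_{\emptyset\neq T\subset S}F(c_{T\sqcup\{s\}})
\longrightarrow F(c_{\{s\}}).
\end{equation}
Every configuration in the middle and right terms has the leg $s$, so we can
take $s$ as the root. Then $c$ becomes a point of $Z(S)$. Up to a path, it is
the image of some $x\in\Conf(S)$. Naturally in $T\subset S$, the space
$F(c_{T\sqcup\{s\}})$ is the fibre of $Z(T\sqcup\{*\})\to Z(T)$ over the
image of $x|_T$.

The map $\Conf(T\sqcup\{*\})\to\Conf(T)$ is a fibre bundle with fibre
$\RR^n\setminus x(T)$~\cite{FN}. If $n\geq3$, all three spaces are simply
connected, so $L$ preserves this fibre sequence in both cases
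of~\eqref{cases}. Lemma~\ref{forget} thus gives
\[
F(c_{T\sqcup\{s\}})\simeq L\big(\RR^n\setminus x(T)\big),
\]
naturally in $T\subset S$. For $T=\emptyset$ we see that $F(c_{\{s\}})$ is
contractible.

The sets $\RR^n\setminus x(T)$, $T\neq\emptyset$, are the finite
intersections of the open sets $\RR^n\setminus\{x(t)\}$, $t\in S$. Their
homotopy colimit is therefore their union~\cite[Proposition~4G.2]{Hatcher}.
If $S$ has at least two elements, the union is $\RR^n$. The right arrow
of~\eqref{pushout} is then an $L$-equivalence, hence so is
$\Sph(c_S)\to\Sph(c)$. Every morphism of $\bC_2$ is a composite of
equivalences and of such inclusions $c_S\to c$. This proves the second claim.

It remains to prove the first claim when $S=\{t\}$. The middle term
of~\eqref{pushout} is then $LS^{n-1}$. The left term is $F(c_{\{t\}})$, which
is contractible, as we see by taking $t$ as the root. Hence $\Sph(c)$ is the
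unreduced suspension of $LS^{n-1}$, which is $L$-equivalent to $S^n$.
\end{proof}

\begin{lemma}\label{total}
The space $\colim_{c\in\bC_2}\Sph(c)$ is $L$-contractible.
\end{lemma}

\begin{proof}
Interchanging colimits in~\eqref{sph} gives
\[
\colim_{c\in\bC_2}\Sph(c)\simeq\colim_{d\in\bC^{\rm op}}F(d)\times W(d),
\qquad W(d):=\colim_{c\in\bC_2}\Map_\bC(d,c).
\]
We claim that each $W(d)$ is $L$-contractible. If $d\in\bC_2$, it is the
colimit of a corepresentable functor, so it is contractible.

Suppose that $|d|$ is a singleton. Then $X(|d|)\simeq Z(\emptyset)$ is
contractible, so $\Map_\bC(d,c)$ is naturally equivalent to the set $|c|$.
Thus $W(d)$ is the classifying space of the $\infty$-category of pairs
$(c,s)$ with $c\in\bC_2$ and $s\in|c|$. Taking $s$ as the root identifies
this $\infty$-category with the right fibration over $\Inj_1$ classified
by~$Z$. Hence $W(d)\simeq\colim_{\Inj_1^{\rm op}}Z$, and the claim follows
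from Lemma~\ref{swindle}.

The space in the lemma is therefore $L$-equivalent to
\[
\colim_{d\in\bC^{\rm op}}F(d)\simeq
\colim_{T\in\Inj_1^{\rm op}}X(T\sqcup\{*\}).
\]
We now take $*$ as the root and apply Lemma~\ref{swindle} once more.
\end{proof}

\begin{proposition}\label{obstruction}
The classifying space $B$ of $\bC_2$ is simply connected, and $H^*(B;\Bbbk)$
is a polynomial ring on one generator of degree $n+1$. If $L=\mathrm{id}$,
then $\Omega B\simeq S^n$.
\end{proposition}

\begin{proof}
By Lemma~\ref{sphere}, the functor $L\Sph$ inverts all morphisms of $\bC_2$,
so it factors through~$B$. As in Quillen's Theorem~B, it is then the family
of fibres of a map
\[
E:=\colim_{c\in\bC_2}L\Sph(c)\longrightarrow B.
\]
These fibres are $LS^n$, and $E$ is $L$-contractible by Lemma~\ref{total}.

If $L=\mathrm{id}$, it follows that $B$ is connected and
$\Omega B\simeq S^n$, so $B$ is simply connected. If $L=L_p$, then
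$B\simeq\colim_{\Inj_2^{\rm op}}X$ is a colimit of simply connected spaces.
The indexing category has contractible nerve, by the natural maps
$S\to S\sqcup[1]\leftarrow[1]$. So $B$ is simply connected in this case too.

The Serre spectral sequence of $E\to B$ with coefficients in $\Bbbk$ has two
rows. It gives a Gysin sequence with an Euler class $e\in H^{n+1}(B;\Bbbk)$.
Since $E$ is $\Bbbk$-acyclic, $H^i(B;\Bbbk)$ vanishes for $0<i\leq n$, and
multiplication by $e$ is an isomorphism
$H^i(B;\Bbbk)\to H^{i+n+1}(B;\Bbbk)$ for all $i\geq0$.
\end{proof}

\begin{example}
For the associative operad, $X(S)$ is the set of cyclic orders of $S$. Then
$\bC_2$ is the category of cyclically ordered sets with at least two elements
and their embeddings, and $B\simeq\mathbb CP^\infty$. This is a form of
Connes' calculation of the classifying space of the cyclic
category~\cite{Connes}.
\end{example}

\section{Operads of round balls}\label{s:balls}

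Let $n$ be odd. Stereographic projection identifies the unit sphere
$S^n\subset\RR^{n+1}$ with $\RR^n\cup\{\infty\}$ so that the closed unit disc
$\DD\subset\RR^n$ becomes a hemisphere. We use three Lie groups:
\begin{itemize}
\item[(i)] the group $\Gamma$ of orientation-preserving M\"obius
transformations of $S^n$,
\item[(ii)] the subgroup $\Gamma_0$ of transformations that map $\DD$ onto
itself, and
\item[(iii)] the contractible subgroup $A$ of the maps
$x\mapsto\lambda x+v$, where $\lambda>0$ and $v\in\RR^n$.
\end{itemize}
The first two are the groups of orientation-preserving isometries of the
hyperbolic spaces of dimensions $n+1$ and $n$. The inclusions
$SO(n+1)\subset\Gamma$ and $SO(n)\subset\Gamma_0$ are thus homotopy
equivalences.

Let $\Ball\cong\Gamma/\Gamma_0$ be the space of closed round balls in $S^n$.
The spherical centre and radius identify it with $S^n\times(0,\pi)$, and the
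map $\beta:\Gamma\to\Ball$, $\beta(g):=g\DD$, is a fibre bundle.

Since $n$ is odd, the antipodal map $\varepsilon$ belongs to $\Gamma$. It
makes $\Gamma$ a group with involution, and it exchanges $\DD$ with the
closure of its complement. Let $\oM\legs S\subset\oT(\Gamma)\legs S$ consist
of the classes $[g]$ for which the balls $g_s\DD$, $s\in S$, have disjoint
interiors. This is a version of Budney's operad~\cite{Budney}.

\begin{lemma}\label{moebius}
The collection $\oM$ is a cyclic suboperad of $\oT(\Gamma)$. Inside
$\Gamma^\bullet$ we have $\oD_n=U\oM\cap A^\bullet$, and coordinate-wise
multiplication is a homeomorphism
\begin{equation}\label{split}
\oD_n(k)\times\Gamma_0^k\cong U\oM(k).
\end{equation}
\end{lemma}

\begin{proof}
If $g_a=h_b\varepsilon$, then $g_a\DD$ and $h_b\DD$ are complementary balls.
The remaining balls $g_s\DD$ lie in $h_b\DD$, and the remaining balls
$h_t\DD$ lie in $g_a\DD$. Hence $\oM$ is closed under gluing. It clearly
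contains the unit.

With $g_0=\varepsilon$, the space $U\oM(k)$ consists of the tuples
$(g_1,\ldots,g_k)$ such that the balls $g_i\DD$ lie in $\DD$ and have
disjoint interiors. The tuples with all $g_i\in A$ form $\oD_n(k)$ by
definition. Every round ball in $\DD$ equals $a\DD$ for a unique $a\in A$,
which depends continuously on the ball. This gives~\eqref{split}.
\end{proof}

To remove the factors $\Gamma_0\simeq SO(n)$ from~\eqref{split}, we replace
$\Gamma$ by a group that acts simply transitively on the sphere.

\begin{proposition}\label{three}
The operads $\oD_1$ and $\oD_3$ are homotopy cyclic.
\end{proposition}

\begin{proof}
Let $K\subset SO(n+1)$ be the group of unit complex numbers if $n=1$, or of
unit quaternions if $n=3$, acting by left multiplication. It contains
$\varepsilon=-1$. Under pointwise multiplication,
\[
K':=\{\gamma:[0,1]\to\Gamma\mid\gamma(0)\in K\}
\]
is a topological group. We take the constant path at $\varepsilon$ as its
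involution. The evaluation $q(\gamma):=\gamma(1)$ is a fibration and a
morphism of groups with involution, and the constant paths form a deformation
retract $K\subset K'$. We define the cyclic operad $\oP\subset\oT(K')$ as the
preimage of $\oM$ under $\oT(q)$.

The fibration $\beta q:K'\to\Ball$ maps $K$ homeomorphically onto the
subspace $S^n\times\{\pi/2\}$ of hemispheres, because $K$ acts simply
transitively on $S^n$. So $\beta q$ is a trivial fibration. Regard
$\oD_n(k)$ as a subspace of $\Ball^k$. Then $U\oP(k)$ is its preimage under
$(\beta q)^k$, and we get trivial fibrations
\begin{equation}\label{shadow}
U\oP(k)\longrightarrow\oD_n(k).
\end{equation}

These maps do not respect composition, so one more step is needed. Let
$A'\subset K'$ be the subgroup of paths in $A$ that start at $1$. Since $A$
is contractible, $q:A'\to A$ is a trivial fibration. Let
$\oD'\subset(A')^\bullet$ be the preimage of $\oD_n\subset A^\bullet$. We
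have morphisms of operads
\[
\oD_n\longleftarrow\oD'\longrightarrow U\oP.
\]
The left one is a trivial fibration in each arity. It equals the right one
followed by~\eqref{shadow}, so the right one is a weak equivalence as well.
\end{proof}

\section{The classification}\label{s:main}

We can now state the two main results.

\begin{theorem}\label{main}
The operad $\oD_n$, $n\geq1$, is homotopy cyclic if and only if $n=1$ or
$n=3$.
\end{theorem}

\begin{theorem}\label{padic}
Let $p$ be a prime and $n\geq3$. The operad $L_p\oD_n$ is homotopy cyclic if
and only if $n=2d-1$, where $d=2$ or $d$ divides $p-1$.
\end{theorem}

We first show that the conditions are necessary. We then construct the
missing examples at odd primes, in Lemma~\ref{sullivan} and
Proposition~\ref{odd}.

\medskip\noindent
{\bf Necessity.}
We use the following known facts about a space $B$ and a class $e$ of degree
$m\geq2$.
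\begin{itemize}
\item[(i)] If $H^*(B;\ZZ)=\ZZ[e]$, then $m=2$ or $m=4$
\cite[Corollary~4L.10]{Hatcher}.
\item[(ii)] If $H^*(B;\FF_p)=\FF_p[e]$, then $m=2d$ is even
\cite[Theorem~4L.9]{Hatcher}, and either $d\leq2$ or $d$ divides $p-1$. The
last assertion is the classical one-variable case of the solution of
Steenrod's problem~\cite{AG}.
\end{itemize}
Applied to the space $B$ of Proposition~\ref{obstruction}, with $m=n+1$,
they give the ``only if'' parts of both theorems.

\medskip\noindent
{\bf Sufficiency.}
Proposition~\ref{three} completes the proof of Theorem~\ref{main}. Since
$L_p$ commutes with $U$, it also settles the case $d=2$ of
Theorem~\ref{padic}. Assume from now on that $n=2d-1\geq3$ and that $d$
divides $p-1$. In particular, $p$ is odd. We write $L=L_p$, and all pullbacks
are homotopy pullbacks. The following construction, due in essence to
Sullivan~\cite{Sullivan}, provides a substitute for the unit quaternions.

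\begin{lemma}\label{sullivan}
There are a simply connected $L$-local pointed space $Y$ and a pointed map
$Y\to LB\Gamma$ such that $LB\Gamma_0\times_{LB\Gamma}Y$ is contractible.
\end{lemma}

\begin{proof}
Let $\mu\subset\mathbb C^\times$ be the discrete group of roots of unity of
$p$-power order. The subgroup $C_d\subset\ZZ_p^\times$ of order $d$ acts on
$\mu$ by exponentiation. Put $N:=\mu\rtimes C_d$. We have
$H^*(B\mu;\FF_p)=\FF_p[t]$, where $t$ is the first Chern class of the
tautological character. The group $C_d$ has order prime to $p$, and it acts
on $t$ through a faithful character $C_d\to\FF_p^\times$. Therefore
$H^*(BN;\FF_p)=\FF_p[t^d]$.

Inducing the tautological character to $N$ gives a representation
$N\to U(d)\subset SO(n+1)$. Its restriction to $\mu$ is the sum of the
characters $z\mapsto z^\zeta$, $\zeta\in C_d$. Its Euler class is thus
$\prod_\zeta\zeta t=\pm t^d$.

Let $Y:=LBN$, with the map to $LB\Gamma$ induced by this representation.
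Since $H_1(BN;\FF_p)=0$, the space $Y$ is simply
connected~\cite[VII.3.2]{BK}. The map $LB\Gamma_0\to LB\Gamma$ is the
completion of the universal sphere bundle $BSO(n)\to BSO(n+1)$, so its fibre
is $LS^n$. The Euler class of its pullback to $Y$ generates the polynomial
ring $H^*(Y;\FF_p)$. By the Gysin sequence, the total space of this pullback
is $\FF_p$-acyclic. It is also $L$-local, being a limit of $L$-local spaces.
Hence it is contractible.
\end{proof}

\begin{proposition}\label{odd}
Under the above assumptions, $L\oD_n$ is homotopy cyclic.
\end{proposition}

\begin{proof}
The model category of simplicial groups is left proper, cf.~\cite{Rezk}.
Simplicial groups with involution therefore model the $\infty$-category of
pointed connected spaces under $BC_2$. The functor $\oT$ of
Example~\ref{torsors} preserves weak equivalences, so it induces a functor
from this $\infty$-category to $\Cyc$.

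As $p$ is odd, $BC_2$ is $L$-contractible. The space of pointed maps from
$BC_2$ to an $L$-local space is thus contractible. Consequently
$B\Gamma\to LB\Gamma\leftarrow Y$ is a diagram under $BC_2$, where
$BC_2\to B\Gamma$ is given by~$\varepsilon$. Taking loops, we get a diagram
of groups with involution
\[
\Gamma\longrightarrow\widehat\Gamma\longleftarrow K,
\qquad\widehat\Gamma:=\Omega LB\Gamma,\quad K:=\Omega Y.
\]
The groups $\Gamma$ and $\Gamma_0$ are connected, so
$\widehat\Gamma\simeq L\Gamma$ and $\Omega LB\Gamma_0\simeq L\Gamma_0$.
Lemma~\ref{sullivan} now gives
\begin{equation}\label{transitive}
L\Gamma_0\times_{\widehat\Gamma}K\simeq*.
\end{equation}

The components of $\oT(\widehat\Gamma)$ are $L$-local. Hence the morphism
$\oM\to\oT(\Gamma)\to\oT(\widehat\Gamma)$ factors through $L\oM$, and we can
form the pullback
\[
\oP:=L\oM\times_{\oT(\widehat\Gamma)}\oT(K)
\]
in $\Cyc$. Its underlying operad is
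$LU\oM\times_{\widehat\Gamma^\bullet}K^\bullet$.

The composite $\oD_n\to LU\oM\to\widehat\Gamma^\bullet$ factors through
$A^\bullet$ by Lemma~\ref{moebius}. The contractible group $A$ is initial in
the $\infty$-category of groups, so $A\to\widehat\Gamma$ factors through~$K$.
This gives a morphism $f:\oD_n\to U\oP$ in $\Op$ that lifts
$\oD_n\to LU\oM$.

It remains to check that $f$ is an $L$-localization in each arity $k$. Since
$A$ is contractible, the map $U\oM(k)\to\Gamma^k$ is homotopic, in the
coordinates~\eqref{split}, to the projection onto $\Gamma_0^k$ followed by
the inclusion. Together with~\eqref{transitive}, this gives
\[
U\oP(k)\simeq
L\oD_n(k)\times\big(L\Gamma_0\times_{\widehat\Gamma}K\big)^k
\simeq L\oD_n(k).
\]
This equivalence is the composite of the projections
$U\oP(k)\to LU\oM(k)\to L\oD_n(k)$. Its composite with $f$ is therefore the
localization map of $\oD_n(k)$. Thus $f$ induces $L\oD_n\simeq U\oP$.
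\end{proof}

This finishes the proof of Theorem~\ref{padic}.

\begin{example}
The operad $L_p\oD_5$ is homotopy cyclic exactly when $p\equiv1\bmod3$. By
Dirichlet's theorem, each $\oD_n$ with $n\geq5$ odd becomes homotopy cyclic
at infinitely many primes. It never does so at $p=2$ or $p=3$.
\end{example}

\begin{nonexample}
The sphere $S^7$ is parallelizable and is an $H$-space, but the octonions
cannot replace the quaternions in Proposition~\ref{three}. The operad $\oD_7$
is not homotopy cyclic, and $L_p\oD_7$ is homotopy cyclic only for
$p\equiv1\bmod4$.
\end{nonexample}

\appendix

\section{Operads without constants}

Operads are often defined without a component of arity $0$, and cyclic
operads are then indexed by sets with at least two elements. Let $\Op^+$ and
$\Cyc^+$ be the corresponding $\infty$-categories, and let $\iota$ denote the
functors that discard arity $0$. Lemma~\ref{forget} used a nullary operation,
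so it is not obvious that our obstruction survives. We show that it does.

We need the following theorem of Horel, Krannich and
Kupers~\cite[Theorem~A]{HKK}, which rests on Lurie's theory of quasi-units.
If $n\geq1$ and $\oQ$ is an operad with $\oQ(0)$ and $\oQ(1)$ weakly
contractible, then
\begin{equation}\label{hkk}
\Map_{\Op}(\oD_n,\oQ)\longrightarrow\Map_{\Op^+}(\iota\oD_n,\iota\oQ)
\end{equation}
is an equivalence.

\begin{theorem}\label{noconstants}
Let $L$ and $n$ be as in~\eqref{cases}. Then $L\iota\oD_n$ is equivalent to
the underlying operad of an object of $\Cyc^+$ if and only if $L\oD_n$ is
homotopy cyclic. Hence Theorems~\ref{main} and~\ref{padic} also hold for
operads without constants.
\end{theorem}

\begin{proof}
The ``if'' part follows by applying $\iota$. For the converse we use the
right adjoint $R$ of $U$, which goes back to Templeton, cf.~\cite{DH}. It
keeps one operation for each choice of the root:
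\[
R\oQ\legs S:=\prod_{r\in S}\oQ(S\setminus\{r\}).
\]
For $x\in R\oQ\legs{S\sqcup\{a\}}$ and $y\in R\oQ\legs{T\sqcup\{b\}}$, the
$r$th coordinate of $x\glue y$ is $x_r\circ_ay_b$ if $r\in S$, and
$y_r\circ_bx_a$ if $r\in T$. The unit is the pair of identities. In each
coordinate, the axioms of Lemma~\ref{thick} follow from those of $\oQ$.

A morphism $\oP\to R\oQ$ is a natural family of maps
$\oP\legs S\to\oQ(S\setminus\{r\})$ that respects the units and the rooted
composites. By~\eqref{root}, this is the same as a morphism $U\oP\to\oQ$.
Both $U$ and $R$ preserve weak equivalences, so the adjunction passes to the
$\infty$-categories. The same formulas work without constants, and
$\iota R=R\iota$.

Let $\Op_0\subset\Op$ and $\Cyc_0\subset\Cyc$ be the full subcategories of
objects whose components are $L$-local, and contractible in arities $0$
and~$1$. Each consists of the objects local with respect to a set of
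morphisms, so each is reflective. The functors $U$ and $R$ preserve these
subcategories. The functor $\iota:\Cyc\to\Cyc^+$ preserves limits and
filtered colimits, so it has a left adjoint. Its restriction to $\Cyc_0$
therefore has a left adjoint $\Lambda$.

Suppose that $\oP\in\Cyc^+$ satisfies $U\oP\simeq L\iota\oD_n$. Naturally in
$\oQ\in\Op_0$, we have
\begin{align*}
\Map(U\Lambda\oP,\oQ)
&\simeq\Map(\Lambda\oP,R\oQ)\simeq\Map(\oP,R\iota\oQ)
\simeq\Map(U\oP,\iota\oQ)\\
&\simeq\Map(\iota\oD_n,\iota\oQ)\simeq\Map(\oD_n,\oQ)
\simeq\Map(L\oD_n,\oQ).
\end{align*}
The second line uses~\eqref{hkk} and the locality of $\oQ$. Both
$U\Lambda\oP$ and $L\oD_n$ belong to $\Op_0$, so they are equivalent by the
Yoneda lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} K.~K.~S.~Andersen and J.~Grodal, The Steenrod problem of
realizing polynomial cohomology rings, \emph{J. Topol.} 1 (2008), 747--760.

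\bibitem{Bergner} J.~E.~Bergner, Rigidification of algebras over multi-sorted
theories, \emph{Algebr. Geom. Topol.} 6 (2006), 1925--1955.

\bibitem{Bousfield} A.~K.~Bousfield, The localization of spaces with respect
to homology, \emph{Topology} 14 (1975), 133--150.

\bibitem{BK} A.~K.~Bousfield and D.~M.~Kan, \emph{Homotopy limits,
completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{Budney} R.~Budney, The operad of framed discs is cyclic,
\emph{J. Pure Appl. Algebra} 212 (2008), 193--196.

\bibitem{Connes} A.~Connes, Cohomologie cyclique et foncteurs
$\mathrm{Ext}^n$, \emph{C. R. Acad. Sci. Paris} 296 (1983), 953--958.

\bibitem{DH} G.~C.~Drummond-Cole and P.~Hackney, Dwyer--Kan homotopy theory
for cyclic operads, \emph{Proc. Edinb. Math. Soc.} 64 (2021), 29--58.

\bibitem{ER} N.~Early and V.~Reiner, On configuration spaces and Whitehouse's
lifts of the Eulerian representations, \emph{J. Pure Appl. Algebra} 223
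(2019), 4524--4535.

\bibitem{FN} E.~Fadell and L.~Neuwirth, Configuration spaces,
\emph{Math. Scand.} 10 (1962), 111--118.

\bibitem{GK} E.~Getzler and M.~M.~Kapranov, Cyclic operads and cyclic
homology, in \emph{Geometry, topology, \& physics}, International Press,
1995, 167--201.

\bibitem{Hatcher} A.~Hatcher, \emph{Algebraic topology}, Cambridge University
Press, 2002.

\bibitem{HKK} G.~Horel, M.~Krannich and A.~Kupers, Two remarks on spaces of
maps between operads of little cubes, arXiv:2211.00908.

\bibitem{HTT} J.~Lurie, \emph{Higher topos theory}, Ann. of Math. Stud. 170,
Princeton University Press, 2009.

\bibitem{Markl} M.~Markl, Cloven operadic categories: An approach to operadic
categories with cardinalities in finite unordered sets,
\emph{Compositionality} 7 (2025), arXiv:2502.09163.

\bibitem{MSS} M.~Markl, S.~Shnider and J.~Stasheff, \emph{Operads in algebra,
topology and physics}, Math. Surveys Monogr. 96, Amer. Math. Soc., 2002.

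\bibitem{MPY} D.~Moseley, N.~Proudfoot and B.~Young, The Orlik--Terao algebra
and the cohomology of configuration space, \emph{Exp. Math.} 26 (2017),
373--380.

\bibitem{Rezk} C.~Rezk, Every homotopy theory of simplicial algebras admits a
proper model, \emph{Topology Appl.} 119 (2002), 65--94.

\bibitem{Sullivan} D.~Sullivan, Genetics of homotopy theory and the Adams
conjecture, \emph{Ann. of Math.} 100 (1974), 1--79.

\end{thebibliography}
\end{document}
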